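# Five and six colours are needed on two-dimensional spheres of algebraic radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherkashin and Voronov proved that the unit-distance graph on a two-dimensional sphere of radius $r>1/2$ needs at least four colours. We show that it needs at least five for every algebraic $r>1/\sqrt3$ other than $1/\sqrt2$, and at least six for every sufficiently large algebraic $r$. No regularity of the colouring is assumed. The main step is that, for algebraic $r$, the ordinary and measurable chromatic numbers are equal.

## 1. Introduction

Let $\chi(r)$ be the least number of colours needed to colour the sphere of radius $r$ in $\mathbb R^3$ so that points at Euclidean distance 1 get different colours. Let $\chi_m(r)$ be the same number when the colour classes must be Lebesgue measurable.

### Known results

- Simmons [14] proved that $\chi(r)\ge4$ for $r\ge1/\sqrt3$ and that $\chi(1/\sqrt2)=4$.
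- Cherkashin and Voronov [1] proved that $\chi(r)\ge4$ for all $r>1/2$, which is sharp for $r\le 0.563\ldots$. They recently extended this to the lower bound $n+1$ for spheres in $\mathbb R^n$ [2].
- Voronov, Neopryatnaya and Dergachev [17] proved by computer that $\chi(r)\ge5$ for $r=\cos(3\pi/10)$ and $r=\cos(\pi/10)$. To my knowledge no other radius was known to need five colours, and none was known to need six.
- Malen [11], adapting Falconer [4], proved that $\chi_m(r)\ge5$ for all but countably many $r>1/\sqrt3$.
- Sirgedas [15] proved that $\chi(r)\le7$ for $r\ge12.44$.

In the plane, de Grey [7] proved $\chi(\mathbb R^2)\ge5$. OpenAI [12] recently proved $\chi(\mathbb R^2)\ge6$ by a reduction to measurable colourings. Such reductions are also known for $\mathbb R^3$ [13] and for $\mathbb R^d$ with $d\ge4$ [3].

### New results

**Theorem 1.** *Let $r$ be algebraic.*

*(a) If $r>1/\sqrt3$ and $r\ne1/\sqrt2$, then $\chi(r)\ge5$.*

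*(b) There is an absolute constant $r_0$ such that $\chi(r)\ge\chi(\mathbb R^2)$ if $r\ge r_0$. Hence, by [12] and [15], $\chi(r)\in\{6,7\}$ for all large algebraic $r$.*

Thus $1/\sqrt2$ is the only algebraic radius above $1/\sqrt3$ at which four colours suffice. Theorem 1 follows at once from the next two theorems.

**Theorem 2.** *For every algebraic $r>1/2$ we have $\chi(r)=\chi_m(r)$.*

**Theorem 3.** *(a) For every real $r>1/\sqrt3$ with $r\ne1/\sqrt2$ we have $\chi_m(r)\ge5$. (b) For all sufficiently large real $r$ we have $\chi_m(r)\ge\chi(\mathbb R^2)$.*

The proofs give no new bound on $\chi(r)$ for transcendental $r$, and they give neither explicit graphs nor a value of $r_0$. The result of [12] is used only for the number 6 in Theorem 1(b).

### Method

The planar argument [12] averages over the isometry group and separates continuous characters from discontinuous ones. We borrow this idea. However, $SO(3)$ is not amenable as a discrete group, so we average only over rotations about one axis.

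The remaining symmetry enters through an extremal problem. A finite configuration and its mirror image occupy the same circles of latitude. For suitable random positions of the configuration, we show that each character either assigns independent random phases to the differences of longitude, or behaves like a continuous character.

Theorem 3(a) combines density points, as in [4], with stable odd cycles, as in [1].

### Notation

Rescale to the unit sphere $S\subset\mathbb C\times\mathbb R$, with its uniform probability measure. Write points as $y=(\zeta,z)$ and call $z$ the *height*. Put $t=\cos\theta=1-1/(2r^2)$. Write $x\sim y$ if $\langle x,y\rangle=t$, and let $C(x)$ be the circle of neighbours of $x$.

Let $A$ be the operator on $L^2(S)$ that averages over the circles $C(x)$. Its eigenvalues are the Legendre values $P_n(t)$. It is compact by Bernstein's inequality
$$|P_n(\cos\varphi)|\le(n\sin\varphi)^{-1/2}.\tag{1}$$

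In Sections 2–4, $t$ is algebraic and $\overline{\mathbb Q}\subset\mathbb C$. Let $X\subset S$ and $G\subset O(3)$ consist of the points and matrices with algebraic entries. Let $\mathbb U$ be the unit circle, acting on $S$ by $u(\zeta,z)=(u\zeta,z)$, and put $T=\mathbb U\cap\overline{\mathbb Q}$. A *character* is a homomorphism into $\mathbb U$, not assumed continuous. The characters of $T$ form a compact metrizable group $\widehat T$.

## 2. Correlations of characters of a number field

Let $K$ be a number field of degree $d$, with ring of integers $\mathcal O$ and adele ring $\mathbb A=K_\infty\times\mathbb A_f$. We use two published theorems.

**Ergodicity** (Lagarias–Neshveyev [9]). *The action of $K^*$ on $\mathbb A$ by multiplication is ergodic for Haar measure.*

**Structure theorem** (Sun [16, Theorem 1.10], extending Frantzikinakis–Host [5]). *Identify $\mathcal O$ with $\mathbb Z^d$ by an integral basis. Fix $\Omega\in\mathbb N$, $n\ge2$ and $\varepsilon>0$, and let $\tilde N$ be the least prime above $\Omega N$. There are positive integers $Q_0,R_0$ with the following property. For all large $N$ and every multiplicative $\xi:\mathcal O\to\mathbb C$ with $|\xi|\le1$, the function $\xi\,1_{\{1,\dots,N\}^d}$ on $(\mathbb Z/\tilde N)^d$ equals $\xi^{\rm st}+\xi^{\rm un}$, where*
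$$|\xi^{\rm st}|\le1,\qquad|\xi^{\rm st}(s+Q_0e_i)-\xi^{\rm st}(s)|\le R_0/N\quad(1\le i\le d),\qquad\|\xi^{\rm un}\|_{U^n}\le\varepsilon .$$
Here $U^n$ is the Gowers norm.

Call a character $\xi$ of $K^*$ *adelic* if some nonzero $M\in L^\infty(\mathbb A)$ satisfies $M(sx)=\xi(s)M(x)$ for all $s\in K^*$. By ergodicity, $|M|$ is constant and $M$ is unique up to a scalar. Multiplication by ideles commutes with $K^*$ and is weak-* continuous. Hence there are continuous characters $\xi_v$ of the groups $K_v^*$, the *components* of $\xi$, such that
$$M(ax)=\prod_v\xi_v(a_v)\,M(x)\quad\text{for every idele }a.\tag{2}$$
In particular $\xi=\prod_v\xi_v$ on $K^*$.

For $s\in K$ put $s^{[N]}=(s/N,s)\in\mathbb A$. Normalize Haar measure so that $N^{-d}\sum_{s\in K}\delta_{s^{[N]}}$ converges to it vaguely. Extend characters by $\xi(0)=0$.

Let $\Sigma$ be a finite set of places containing the archimedean ones. Let $\phi$ be a compactly supported function on $\prod_{v\in\Sigma}K_v^2$. Assume it is smooth in the archimedean variables, and locally constant and supported on integers in the others. Extend $\phi$ to $\mathbb A^2$ by the indicator of $\prod_{v\notin\Sigma}\mathcal O_v^2$. For pairwise non-proportional binary linear forms $\ell_1,\dots,\ell_n$ over $\mathcal O$, with $n\ge2$, put
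$$\Lambda_N(f_1,\dots,f_n)=N^{-2d}\sum_{\mathbf p\in\mathcal O^2}\phi(\mathbf p^{[N]})\prod_jf_j(\ell_j(\mathbf p)).$$
The next lemma is a number-field relative of the asymptotics in [6].

**Lemma 4.** *Let $\xi_1,\dots,\xi_n$ be characters of $K^*$. If one of them is not adelic, then $\Lambda_N(\xi_1,\dots,\xi_n)\to0$. Otherwise*
$$\limsup_N|\Lambda_N(\xi_1,\dots,\xi_n)|\le\Big|\int_{\prod_{v\in\Sigma}K_v^2}\phi(\mathbf p)\prod_{v\in\Sigma}\prod_j\xi_{j,v}(\ell_j(\mathbf p_v))\,d\mathbf p\Big|.$$

*Proof.* Take any subsequence along which $\Lambda_N$ converges. Refine it so that each $N^{-d}\sum_s\xi_j(s)\delta_{s^{[N]}}$ converges vaguely. The limit has a density $M_j$ with $|M_j|\le1$ and $M_j(sx)=\xi_j(s)M_j(x)$ for $s\in K^*$. We claim that
$$\lim\Lambda_N(\xi_1,\dots,\xi_n)=\int_{\mathbb A^2}\phi\prod_jM_j\circ\ell_j.\tag{3}$$
This suffices. If $\xi_j$ is not adelic, then $M_j=0$. Otherwise, by (2), $M_j(x)$ is $\prod_{v\in\Sigma}\xi_{j,v}(x_v)$ times a function of the other coordinates bounded by 1.

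Call a function of $s$ *regular* if it has the form $h(s^{[N]})$, with $h$ continuous and $|h|\le2^d$. We need two facts.

*(a) Given $\varepsilon>0$, along a further subsequence $\xi_j$ can be replaced by a regular function at a cost of at most $\varepsilon+o(1)$ in $\Lambda_N$. This holds for any functions bounded by $2^d$ in the other slots.*

The vectors $\mathbf p$ and the values $\ell_j(\mathbf p)$ lie in boxes of side $O(N)$. Apply the structure theorem to each orthant of such a box, changing the signs of the basis, with $\Omega$ large enough to prevent wrap-around. The coordinate hyperplanes contribute $o(1)$. By Arzelà–Ascoli, along a subsequence the sum of the structured parts is within $o(1)$ of a regular function on the box.

For the uniform parts, expand the weight $\phi(\mathbf p^{[N]})$ in additive characters of $(\mathcal O/\tilde N)^2$. By smoothness, the sum of the absolute values of the coefficients is bounded in $N$. For large $N$, all determinants of pairs of forms are invertible modulo $\tilde N$. So each additive character can be absorbed into $f_1$ and $f_2$ without changing their $U^n$ norms. The generalized von Neumann inequality (repeated Cauchy–Schwarz, see [8]) then bounds the contribution by a fixed multiple of the $U^n$ norm of the uniform part.

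*(b) If all slots except the $j$-th hold regular functions and $f_j$ is bounded, then $\Lambda_N=N^{-d}\sum_sf_j(s)\psi(s^{[N]})+o(1)$ for some $\psi\in C_c(\mathbb A)$. The size and support of $\psi$ are bounded independently of the regular functions.*

Indeed, the sums over the fibres of $\ell_j$ are uniformly convergent Riemann sums.

Now choose continuous $M_j'$ with $|M_j'|\le1$, close to $M_j$ in $L^1$ of the relevant compact set. Replace $\xi_j(s)$ by $M_j'(s^{[N]})$, one $j$ at a time. To estimate one such change, first make the remaining characters regular by (a), at arbitrarily small cost. By (b), the change then tends to $\int(M_j-M'_j)\psi=O(\|M_j-M_j'\|_1)$. After all replacements, $\Lambda_N$ is a Riemann sum for $\int\phi\prod_j M_j'\circ\ell_j$. Letting $M_j'\to M_j$ gives (3). ∎

## 3. Random algebraic rotations

### 3.1 Two kinds of characters

Let $\xi$ be a character of $\overline{\mathbb Q}^*$. Its *rank* on a number field $K$ is the least size of a finite set $\Sigma$ of places such that $\xi|_{K^*}=\prod_{v\in\Sigma}\xi_v$, with each $\xi_v$ continuous on $K_v^*$. The rank is $\infty$ if there is no such set. By weak approximation, the nontrivial factors are unique. The rank does not decrease when $K$ grows. If $\xi|_{K^*}$ is adelic, its number of nontrivial components is at least the rank.

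Say that $\xi$ has *finite type* if its ranks are bounded. These characters form a group. Once the rank has become constant, uniqueness shows that the places and the factors are compatible under field extension. So a character of finite type has the form
$$\xi=\prod_{w\in P}\xi_w .$$
Here $P$ is a finite set of places of $\overline{\mathbb Q}$, and $\xi_w$ is continuous on $K_w^*$ for every number field $K$.

From now on, number fields $K$ contain $i$ and are stable under complex conjugation. Put $K^+=K\cap\mathbb R$. Let $w_0$ be the place given by $\overline{\mathbb Q}\subset\mathbb C$.

To $\omega\in\widehat T$ attach the character $\xi(s)=\omega(s/\bar s)$ of $\overline{\mathbb Q}^*$. Let $\mathcal U$ be the set of $\omega$ for which $\xi$ is not of finite type.

Suppose $\xi$ has finite type. It is trivial on real numbers, so weak approximation in a large $K^+$ shows that $\xi_{w_0}$ is trivial on $\mathbb R^*$. Hence $\xi_{w_0}(s)=(s/\bar s)^m$ for some $m\in\mathbb Z$, with $m=0$ if $w_0\notin P$. Let $\mathcal F_m$ be the set of these $\omega$, and put $\mathcal F=\bigcup_m\mathcal F_m$. Since $u=(1+u)/(1+\bar u)$,
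$$\omega(u)\,u^{-m}=\prod_{w\in P\setminus\{w_0\}}\xi_w\Big(\frac{1+u}2\Big)\qquad(\omega\in\mathcal F_m,\ u\in T\setminus\{-1\}).\tag{4}$$

The sets $\mathcal F_m$ and $\mathcal U$ are Borel. Indeed, the characters of $K^*$ with rank at most a given number and a given factor at $w_0$ form a $\sigma$-compact set.

### 3.2 The rotations

For $\iota=(i_1,\dots,i_5)\in\mathbb N^5$ write
$$\operatorname{Limsup}_\iota=\limsup_{i_1}\cdots\limsup_{i_5}.$$
For uniformly bounded functions on a finite measure space, Fatou's lemma gives $\operatorname{Limsup}\int\le\int\operatorname{Limsup}$.

For points $y=(\zeta,z)$ and $y'$ of $X$ other than the poles, and for $\omega\in\mathcal F_m$, put
$$\operatorname{ph}(y)=\zeta/\bar\zeta,\qquad \operatorname{err}_\omega(y,y')=\max\{|\omega(u)-u^m|:u\in T,\ y\sim uy'\}.$$
An empty maximum is 0.

**Proposition 5.** *Let $W\subset X$ be finite and nonempty. There are random rotations $g_\iota\in G$, each taking finitely many values and sending no point of $W$ to a pole, with the following properties.*

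*(i) For $x\in W$ and continuous $\psi$ on $S$, $\operatorname{Limsup}_\iota|\mathbb E\,\psi(g_\iota x)-\int\psi|=0$.*

*(ii) For each $\omega\in\mathcal U$ there is $n_0\ge2$ such that*
$$\operatorname{Limsup}_\iota\Big|\mathbb E\prod_{x\in W'}\omega(\operatorname{ph}(g_\iota x))^{n_x}\Big|=0$$
*whenever $W'\subset W$ has no antipodal pair and the integers $n_x$ are not all divisible by $n_0$.*

*(iii) For $\omega\in\mathcal F$ and $x,x'\in W$, with the two rotations chosen independently,*
$$\operatorname{Limsup}_\iota\operatorname{Limsup}_{\iota'}\mathbb E\operatorname{err}_\omega(g_\iota x,g_{\iota'}x')=0 .$$

*Proof.* **Coordinates.** Write each $x\in W$ as the image of a pair of algebraic integers $(a_x,b_x)$ under the Hopf map
$$(a,b)\mapsto\frac{(2a\bar b,\ |a|^2-|b|^2)}{|a|^2+|b|^2}.$$
For nonzero $\mathbf p=(p_1,p_2)\in\overline{\mathbb Q}^2$, the matrix $\left(\begin{smallmatrix}p_1&p_2\\-\bar p_2&\bar p_1\end{smallmatrix}\right)$ induces a rotation $g\in G$, and
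$$gx=\frac{(2\ell_x\ell_x',\ \ell_x\bar\ell_x-\ell_x'\bar\ell_x')}{\ell_x\bar\ell_x+\ell'_x\bar\ell'_x},\qquad\ell_x=a_xp_1+b_xp_2,\quad\ell_x'=\bar b_xp_1-\bar a_xp_2.\tag{5}$$
Thus $\omega(\operatorname{ph}(gx))=\xi(\ell_x)\xi(\ell_x')$. If $W'$ has no antipodal pair, the forms $\ell_x,\ell'_x$ with $x\in W'$ are pairwise non-proportional.

**Signs.** Take a tower $K_1\subset K_2\subset\cdots$ with union $\overline{\mathbb Q}$ and with $t,a_x,b_x\in K_1$. Whenever a place of $K_n^+$ splits in $K_n$, give the two places above it opposite signs. Do this inductively, so that a place lying above a signed place inherits its sign.

Every place $w\ne w_0$ of $\overline{\mathbb Q}$ eventually gets a sign $\beta_w$. If $w$ lies over a prime $p$, it is split once $\sqrt{8p-1}\in K_n^+$, because $1-8p$ is a square in $\mathbb Q_p$. An archimedean place that never splits embeds $\overline{\mathbb Q}\cap\mathbb R$ in $\mathbb R$, and the only such embedding is the identity.

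**Local laws.** Given $\iota$, put $\eta=1/i_1$, $K=K_{i_2}$, $h=i_4$ and $N=i_5$. Let $\Sigma$ consist of the archimedean places of $K^+$ and those over primes at most $i_3$. For $v\in\Sigma$ write $K_v=K\otimes_{K^+}K_v^+$, the product of the completions of $K$ above $v$. Define two absolutely continuous laws for $\mathbf p\in K_v^2$.

- *Scattering.* Choose $x\in W$ uniformly. Choose $s_0,\dots,s_h$ independently and uniformly in the unit ball of $K_v$ for the maximum norm. Put $\mathbf p=s_0(b_x,-a_x)+s_1\cdots s_h(\bar a_x,\bar b_x)$.
- *Clustering*, defined when $v$ splits. The values of $p_1,p_2,\bar p_1,\bar p_2$ at the place of sign $+1$ are coordinates on $K_v^2$. Choose them uniformly within $1/h$ of $(m_1,m_2,-m_2,m_1)$. Here $(m_1,m_2)\in\mathbb Z^2$ is a fixed vector at which no $\ell_x$ or $\ell'_x$ vanishes.

At the centre of the clustering law we have $\bar\ell_x=\ell_x'$ and $\bar\ell_x'=-\ell_x$. So by (5), as $h\to\infty$ under this law, the point $gx=(\zeta,z)$ satisfies
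$$1/z\to0,\qquad\zeta/z\to\beta,\qquad\bar\zeta/z\to-\beta\tag{6}$$
at the place of sign $\beta$ above $v$, for both $\beta=\pm1$.

At the place below $w_0$, let $\phi_v$ be a smooth radial probability density on $\mathbb C^2$ with compact support. At a split place, use scattering with probability $\eta$ and clustering otherwise. At the remaining places use scattering. In these last two cases let $\phi_v$ be a probability density within $1/h$ of the chosen law in $L^1$, of the kind allowed in Lemma 4.

Put $\phi=\prod_{v\in\Sigma}\phi_v$. Choose $\mathbf p\in\mathcal O_K^2$ with probability proportional to $\phi(\mathbf p^{[N]})$, discarding the asymptotically negligible set where some $\ell_x$ or $\ell_x'$ vanishes. Let $g_\iota$ be the resulting rotation. For the finitely many $N$ at which this is undefined, choose any admissible rotation.

As $N\to\infty$, the joint law of the components of $\mathbf p^{[N]}$ over $\Sigma$ tends to $\phi$. This gives (i), because the density at $w_0$ is radial.

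**Proof of (ii).** The integers $n$ for which $\xi^n$ has finite type form a proper subgroup of $\mathbb Z$. So they lie in $n_0\mathbb Z$ for some $n_0\ge2$. Pick $x\in W'$ with $n_0\nmid n_x$. The rank of $\xi^{n_x}$ on $K$ tends to infinity with $K$.

Apply Lemma 4 to the forms $\ell_y,\ell_y'$ and the characters $\xi^{n_y}$, for $y\in W'$. If one of these characters is not adelic on $K$, the limit in $N$ is zero. Otherwise we get a product of local integrals, each of modulus at most 1.

Consider $v$ not below $w_0$ such that the component $\psi$ of $\xi^{n_x}$ on $K_v^*$ is nontrivial. With probability at least $\eta/|W|$, the law at $v$ is scattering with this $x$. In that case $\ell_x$ is a nonzero constant times $s_1\cdots s_h$. As $h\to\infty$, every other form tends in probability to a nonzero constant times $s_0$. Also
$$\mathbb E\,\psi(s_1\cdots s_h)=(\mathbb E\,\psi(s_1))^h\to0,$$
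since a nontrivial continuous character is not almost everywhere constant on the unit ball. So the upper limit in $h$ of the modulus of the local integral is at most $1-\eta/|W|$.

Letting $\Sigma$ and then $K$ grow gives arbitrarily many such places while $\eta$ stays fixed. This proves (ii).

**Proof of (iii).** For $y=(\zeta,z)$ and $y'=(\zeta',z')$, the relation $y\sim uy'$ reads
$$\bar\zeta\zeta'u^2+2(zz'-t)u+\zeta\bar\zeta'=0.$$
Fix $y$ and let $y'=g_{\iota'}x'$. Once $K'$ and $\Sigma'$ are large, clustering occurs at all $w\in P\setminus\{w_0\}$ with probability at least $1-|P|\eta'$. Divide the equation by $z'$. By (6), it tends $w$-adically to $\beta_w\bar\zeta u^2+2zu-\beta_w\zeta=0$, whose roots are
$$u_w^\pm(y)=\frac{-z\pm1}{\beta_w\bar\zeta}.$$
The roots $u$ have degree at most 2 over $K'$ once $K'$ contains the coordinates of $y$. The field $K'_w$ has only finitely many quadratic extensions, and $\xi_w$ is continuous on their compositum. Hence (4) gives
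$$\operatorname{Limsup}_{\iota'}\mathbb E\operatorname{err}_\omega(y,y')\le\sum_{w\in P\setminus\{w_0\}}\max_\pm\Big|\xi_w\Big(\frac{1+u_w^\pm(y)}2\Big)-1\Big|,$$
provided that no $u_w^\pm(y)$ equals $-1$.

Now let $y=g_\iota x$. The numbers $u_w^\pm(y)$ lie in $K$. Under clustering they tend $w$-adically to 1 by (6), so the right side tends to 0. The other cases have probability at most $|P|\eta$, and $\operatorname{err}_\omega\le2$. Letting $\eta\to0$ proves (iii). ∎

## 4. Proof of Theorem 2

Suppose $X$ has a proper $k$-colouring. We show that $\chi_m(r)\le k$. Put
$$2\gamma=\min\Big\{\sum_{i=1}^k\langle c_i,Ac_i\rangle:\ c_i\ge0\text{ measurable},\ \sum_ic_i=1\Big\}.$$
The minimum exists because $A$ is compact.

Suppose first that $\gamma=0$. Partition $S$ into measurable sets $A_i\subset\{c_i>0\}$. Almost every edge is then properly coloured. Move any finite subset of $S$ by a uniformly random rotation from a small ball around the identity. Almost surely all its edges are properly coloured afterwards. With probability close to 1, each of its points that was a density point of some $A_i$ lands in that $A_i$. By compactness of $\{1,\dots,k\}^S$, there is a proper $k$-colouring of $S$ that gives colour $i$ to all density points of $A_i$. It is Lebesgue measurable, as required.

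From now on we assume $\gamma>0$ and derive a contradiction.

### 4.1 Tests

For a finitely supported symmetric $D:X^2\to\mathbb R$ and a kernel $\kappa$ on $X$, put $D(\kappa)=\sum_{x,y}D(x,y)\kappa(x,y)$. Call $D$ a *$\delta$-test* if the following hold.

- (T1) $D(1_{c(x)=c(y)})\ge\gamma$ for every proper $k$-colouring $c$ of $X$.
- (T2) $\sum_{x,y}|D(x,y)|\le3$.
- (T3) $\sum_x\big(\sum_yD(x,y)^2\big)^{1/2}\le\delta$.

The $\delta$-tests form a convex $G$-invariant set.

Fix a heat operator $H$ on $S$ with $\|A-HAH\|\le\gamma/10$. Let $q\ge0$ be the continuous kernel of $HAH$.

For points $y,y'$ of heights $z,z'$, put $\Delta=1-t^2-z^2-z'^2+2tzz'$. If $\Delta>0$, there are exactly two numbers $u_\pm=u_\pm(y,y')\in\mathbb U$ with $y\sim u_\pm y'$. They depend continuously on $y,y'$, and lie in $T$ when $y,y'\in X$.

The two heights of a uniformly random edge have density $b_*=\frac2\pi\Delta^{-1/2}1_{\Delta>0}$ relative to the heights of two independent uniform points. Fix a continuous symmetric function $b(z,z')$, compactly supported in $\{\Delta>0\}$, with $0\le b\le b_*$ and $\iint(b_*-b)\le\gamma/10$. For a $T$-invariant symmetric kernel $\kappa$, define the symmetric function
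$$\Psi_\kappa(y,y')=q(y,y')\,\kappa(y,y')-\tfrac12\,b(z,z')\sum_\pm\kappa(y,u_\pm y').$$

**Lemma 6.** *For every $\delta>0$ there is a convex weak neighbourhood $\mathcal N$ of the uniform measure with the following property. For each finitely supported probability measure $\tau\in\mathcal N$ on $X$, there is a $\delta$-test $D_\tau$ with $D_\tau(\kappa)=\iint\Psi_\kappa\,d\tau\,d\tau$ for all $T$-invariant symmetric $\kappa$.*

*Proof.* Put $Q(y,y')=q(y,y')\tau(y)\tau(y')$. Let $V\subset T$ be finite. For every $y,y'$, every $u\in V$ and both signs, put mass $b(z,z')\tau(y)\tau(y')/(2|V|)$ on the edge $(uy,uu_\pm y')$. Let $E$ be the symmetrization of this measure, and put $D_\tau=Q-E$. The formula for $D_\tau(\kappa)$ is immediate. The total mass of $Q+E$ tends to at most 2 as $\tau$ tends to the uniform measure, which gives (T2).

For (T1), let $c$ be a proper colouring. Then $E$ contributes 0. The matrix $Q$ contributes $\sum_i\langle\tilde c_i,A\tilde c_i\rangle$, where $\tilde c_i=H(1_{c=i}\,\tau)\ge0$. For $\tau$ close to uniform, $\sum_i\tilde c_i\ge2^{-1/2}$ everywhere. So this contribution is at least $\gamma$.

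For (T3), let $\bar\tau$ be the law of the height under $\tau$, and let $a$ be its largest atom. The matrix $Q$ contributes at most $\|q\|_\infty\sqrt a$.

The points of $X$ of a given height form one orbit of the abelian group $T$. Choosing a Følner set $V$, we can therefore ensure that $E$ has at most $2|V|$ nonzero rows at each height. A row at height $z$ has at most two nonzero entries at height $z'$, each at most $\|b\|_\infty\bar\tau(z)\bar\tau(z')/|V|$. So $E$ contributes at most $2\|b\|_\infty\sqrt{2a}$. Finally, $a\to0$ as $\tau$ tends to the uniform measure. ∎

### 4.2 An extremal kernel

Fix $\varepsilon\in(0,1/4]$ with
$$13\sqrt\varepsilon\,(\|q\|_\infty+\|b\|_\infty)/\gamma\le\gamma/10.\tag{7}$$
Then fix $\delta>0$, small in terms of $\varepsilon$ alone, as required in Lemma 7 below. "Test" now means $\delta$-test.

Let $\mathcal P$ be the set of real positive semidefinite kernels on $X$ with diagonal at most 1. It is convex, and compact in the product topology. By the minimax theorem,
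$$\lambda:=\inf_{D\text{ a test}}\ \max_{\kappa\in\mathcal P}D(\kappa)=\max_{\kappa\in\mathcal P}\ \inf_{D\text{ a test}}D(\kappa).$$
Since a proper $k$-colouring of $X$ exists, (T1) and (T2) give $\gamma\le\lambda\le3$.

The maximizers on the right form a compact convex $T$-invariant set. By the Markov–Kakutani theorem there is a $T$-invariant $\kappa\in\mathcal P$ with
$$D(\kappa)\ge\lambda\quad\text{for every test }D.\tag{8}$$

Write $\kappa(x,y)=\langle f_x,f_y\rangle$, where the vectors $f_x$ generate a separable complex Hilbert space $\mathcal H$. The formula $\pi(u)f_x=f_{ux}$ defines a unitary representation of $T$. Its spectral measure splits $\mathcal H$ as $\mathcal H_{\mathcal U}\oplus\mathcal H_{\mathcal F}$. Accordingly write $f_x=f_x^{\mathcal U}+f_x^{\mathcal F}$.

Now fix a test $D$ with $\max_{\mathcal P}D\le\lambda+\varepsilon$, and let $W$ index its nonzero rows. Semidefinite duality gives $\mu_0:W\to[0,\infty)$ such that $\operatorname{diag}\mu_0-D$ is positive semidefinite and $\sum\mu_0\le\lambda+\varepsilon$. Put
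$$\mu(x)=\mu_0(x)+\varepsilon\sum_y|D(x,y)|,\qquad\text{so that}\qquad\gamma\le\mu(W)\le\lambda+4\varepsilon\le4.$$
Apply Proposition 5 to $W$. Let $\tau_\iota$ be the law of $g_\iota x$, where $x$ is chosen independently with law $\mu/\mu(W)$.

**Lemma 7.** *If $\delta$ is small enough in terms of $\varepsilon$, then every $\mathbf e\in\mathcal H_{\mathcal U}$ with $\|\mathbf e\|\le1$ satisfies*
$$\operatorname{Limsup}_\iota\int\sup_{u\in T}|\langle\pi(u)f_y,\mathbf e\rangle|\,d\tau_\iota(y)\le13\sqrt\varepsilon/\gamma .$$

*Proof.* Below, $C_\varepsilon$ denotes constants depending only on $\varepsilon$.

**Step 1: every copy of $W$ carries an approximate eigenvector.** The operator $B=(\operatorname{diag}\mu)^{-1}D$ is self-adjoint on $L^2(\mu)$. Its norms on $L^1(\mu)$ and $L^\infty(\mu)$ are at most $1/\varepsilon$, and its spectrum lies in $[-1/\varepsilon,1]$.

For $g\in G$ put $f^g=(f_{gx})_{x\in W}\in L^2(\mu;\mathcal H)$. The image of $D$ under $g$ is a test, so (8) gives
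$$\langle(1-B)f^g,f^g\rangle\le\mu(W)-\lambda\le4\varepsilon.$$
By approximating $\max(s,0)$, choose a real polynomial $p$, depending only on $\varepsilon$, such that $p(0)=0$ and
$$|p(s)|\le1,\qquad(1-p(s))^2\le1-s+\varepsilon\qquad(-1/\varepsilon\le s\le1).$$
Then $R=p(B)$ is a contraction on $L^2(\mu)$, and $\|f^g-Rf^g\|^2\le8\varepsilon$ for all $g\in G$.

**Step 2: compare a copy with its mirror image.** Let $J(\zeta,z)=(\bar\zeta,z)$. Then $y=\operatorname{ph}(y)\,Jy$. So for $g=g_\iota$ we have $f^g=Zf^{Jg}$, where the unitary operator $Z$ acts on coordinate $x$ by $\pi(\operatorname{ph}(gx))$. Step 1, applied to $g$ and to $Jg$, gives
$$\|f^g-RZRf^{Jg}\|\le2\sqrt{8\varepsilon}\le6\sqrt\varepsilon.$$

Project onto the cyclic subspace of $\mathbf e$. Identify it with $L^2(\sigma_{\mathbf e})$, where $\sigma_{\mathbf e}$ is the spectral measure of $\mathbf e$. Let $F_y$ be the image of $f_y$. Then $|\langle\pi(u)f_y,\mathbf e\rangle|\le\int|F_y|\,d\sigma_{\mathbf e}$ for all $u$. At a character $\omega$, the operator $Z$ becomes the diagonal matrix $Z_\omega$ with entries $\omega(\operatorname{ph}(gx))$. Cauchy–Schwarz and $\mu(W)\le4$ give
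$$\sum_x\mu(x)\int|F_{gx}|\,d\sigma_{\mathbf e}\le12\sqrt\varepsilon+2\Big(\int\|RZ_\omega R\|_{2\to1}^2\,d\sigma_{\mathbf e}(\omega)\Big)^{1/2}.$$
The measure $\sigma_{\mathbf e}$ is carried by $\mathcal U$. By Fatou's lemma it is therefore enough to prove
$$\operatorname{Limsup}_\iota\mathbb E\,\|RZ_\omega R\|^2_{2\to1}\le C_\varepsilon\delta\qquad(\omega\in\mathcal U),\tag{9}$$
and to take $\delta$ with $4C_\varepsilon\delta\le\varepsilon$.

**Step 3: proof of (9).** Since $p(0)=0$, duality gives
$$\|RZ_\omega R\|_{2\to1}^2=\|R\bar Z_\omega R\|^2_{\infty\to2}\le\|R\bar Z_\omega R\|_{\infty\to\infty}\|R\bar Z_\omega R\|_{\infty\to1}\le C_\varepsilon\|BZ_\omega B\|_{\infty\to1}.$$
Split $W$ into two sets without antipodal pairs. The last norm is at most the sum, over these two sets $W'$, of
$$\Theta(Z)=\sup_{\|a\|_\infty,\|a'\|_\infty\le1}\Big|\sum_{x\in W'}Z_x\frac{(Da)_x(Da')_x}{\mu(x)}\Big|,\qquad Z_x=\omega(\operatorname{ph}(gx)).$$

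The function $\Theta$ is continuous on $\mathbb U^{W'}$. Approximate it by trigonometric polynomials and use Proposition 5(ii). This shows that $\operatorname{Limsup}\mathbb E\,\Theta$ is unchanged if the $Z_x$ are multiplied by independent uniform $n_0$-th roots of unity. After conditioning on $g$, it suffices to bound $\mathbb E\,\Theta$ for independent $Z_x$ of mean zero and modulus one.

Symmetrize with independent random signs $\epsilon_x$, take real and imaginary parts, and polarize. Up to an absolute constant, we are left with
$$\mathbb E\sup_{a\in[-1,1]^W}\Big|\sum_{x\in W'}\epsilon_x\,r_x\frac{(Da)_x^2}{\mu(x)}\Big|,\qquad r_x\in[-1,1]\text{ fixed}.$$
Since $|(Da)_x|\le\mu(x)/\varepsilon$, each summand is a $(2/\varepsilon)$-Lipschitz function of $(Da)_x$ that vanishes at 0. The contraction principle [10, Theorem 4.12] says that applying 1-Lipschitz functions vanishing at 0 to the coordinates at most doubles such an expected supremum. So the expression is at most
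$$\frac4\varepsilon\,\mathbb E\sup_a\Big|\sum_{x\in W'}\epsilon_x(Da)_x\Big|=\frac4\varepsilon\sum_y\mathbb E\Big|\sum_{x\in W'}\epsilon_xD(x,y)\Big|\le\frac{4\delta}\varepsilon,$$
by (T3). This proves (9). ∎

### 4.3 A test that violates (8)

Let $\lim_\iota$ be the iterated limit along a fixed nonprincipal ultrafilter on $\mathbb N$, in the same order as $\operatorname{Limsup}_\iota$. It is a limit along an ultrafilter on $\mathbb N^5$, and it is at most $\operatorname{Limsup}_\iota$.

Let $\pi_0$ be the continuous representation of $\mathbb U$ on $\mathcal H_{\mathcal F}$ that acts by $u^m$ on the spectral subspace of $\mathcal F_m$. By Proposition 5(i), there is a measurable $\Phi:S\to\mathcal H_{\mathcal F}$ with $\|\Phi(y)\|\le1$ such that
$$\lim_\iota\int\langle f_y^{\mathcal F},\psi(y)\rangle\,d\tau_\iota(y)=\int_S\langle\Phi,\psi\rangle\qquad\text{for all continuous }\psi:S\to\mathcal H.$$
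Put $\Phi_0(y)=\int_{\mathbb U}\pi_0(u)\Phi(u^{-1}y)\,du$. Then $\Phi_0(uy)=\pi_0(u)\Phi_0(y)$.

Consider the normalized image of $b\,d\tau_\iota\,d\tau_{\iota'}$ under $u_+$. In the limit $\lim_\iota\lim_{\iota'}$ it tends to Haar measure on $\mathbb U$, by Proposition 5(i). By Proposition 5(iii) and Fatou's lemma, the average of $\|(\pi(u)-\pi_0(u))\Phi\|_2^2$ under it tends to 0. So there is a finitely supported probability measure $\vartheta$ on $T$ such that
$$\Phi_1(y)=\int\pi(u)\Phi(u^{-1}y)\,d\vartheta(u)\qquad\text{satisfies}\qquad\|\Phi_1-\Phi_0\|_2\le\gamma/10.$$
Put $\tau'_\iota=\vartheta*\tau_\iota$. These measures also tend to the uniform measure. We claim that
$$\lim_\iota\lim_{\iota'}\iint\Psi_\kappa\,d\tau'_\iota\,d\tau'_{\iota'}\le\gamma/2.\tag{10}$$
Split $\kappa(x,y)=\langle f_x^{\mathcal U},f_y^{\mathcal U}\rangle+\langle f_x^{\mathcal F},f_y^{\mathcal F}\rangle$ in the definition of $\Psi_\kappa$.

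**The $\mathcal U$-part.** Apply Lemma 7 in the inner limit, with $\mathbf e=f_y^{\mathcal U}$. By (7), this part has modulus at most $\gamma/10$.

**The $q$-term of the $\mathcal F$-part.** Its limit is $\langle\Phi_1,HAH\Phi_1\rangle$. This is within $3\gamma/10$ of $\langle\Phi_0,A\Phi_0\rangle$.

**The $b$-term of the $\mathcal F$-part.** The integrand $\frac12b\sum_\pm\langle f_y^{\mathcal F},\pi(u_\pm)f_{y'}^{\mathcal F}\rangle$ depends only on the two heights. So we may use $\tau_\iota,\tau_{\iota'}$ in place of $\tau'_\iota,\tau'_{\iota'}$.

We next show that $\pi$ may be replaced by $\pi_0$. Let $\sigma$ be a finite measure dominating all spectral measures of $\pi$. Let $\alpha_\iota^2$, with $\alpha_\iota\ge0$, be the $\sigma$-density of the $\tau_\iota$-average of the spectral measures of the vectors $f_y^{\mathcal F}$. The functions $\alpha_\iota$ lie in the unit ball of $L^2(\sigma)$; let $\alpha$ be their weak limit. For $\omega\in\mathcal F$ put
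$$e_{\iota\iota'}(\omega)=\Big(\iint\operatorname{err}_\omega^2\,d\tau_\iota\,d\tau_{\iota'}\Big)^{1/2},\qquad e_\iota=\operatorname{Limsup}_{\iota'}e_{\iota\iota'}.$$
By Cauchy–Schwarz, the replacement costs at most $\|b\|_\infty\int_{\mathcal F}e_{\iota\iota'}\alpha_\iota\alpha_{\iota'}\,d\sigma$. Fatou's lemma gives $\lim_{\iota'}\|(e_{\iota\iota'}-e_\iota)_+\,\alpha_\iota\|_2=0$. Hence
$$\lim_{\iota'}\int_{\mathcal F} e_{\iota\iota'}\alpha_\iota\alpha_{\iota'}\,d\sigma\le\int_{\mathcal F} e_\iota\alpha_\iota\alpha\,d\sigma\le\|e_\iota\alpha\|_2 .$$
The right side has limit 0 in $\iota$, by Proposition 5(iii) and Fatou's lemma.

The limit of the $b$-term is therefore
$$\iint\frac b2\sum_\pm\langle\Phi(y),\pi_0(u_\pm)\Phi(y')\rangle\,dy\,dy'=\iint\frac b2\sum_\pm\langle\Phi_0(y),\Phi_0(u_\pm y')\rangle\,dy\,dy'.$$
The equality follows by rotating $y$ and $y'$ independently about the axis and averaging. With $b_*$ in place of $b$, the right side would be $\langle\Phi_0,A\Phi_0\rangle$. So it is within $\gamma/10$ of that number. The three estimates together prove (10).

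By (10), we can choose $\iota_1,\iota_2,\dots$ successively so that every $\tau'_{\iota_j}$ lies in $\mathcal N$ and
$$\iint\Psi_\kappa\,d\tau'_{\iota_i}\,d\tau'_{\iota_j}\le0.6\,\gamma\qquad(i<j).$$
Let $\tau$ be the average of the first $n$ of these measures. For large $n$, Lemma 6 gives a test with
$$D_\tau(\kappa)\le0.6\,\gamma+\|\Psi_\kappa\|_\infty/n<\gamma\le\lambda .$$
This contradicts (8) and proves Theorem 2. ∎

## 5. Proof of Theorem 3

### 5.1 Five colours

Here $-1/2<t<1$ and $t\ne0$. Suppose $c$ is a proper measurable 4-colouring of $S$. Choose Borel sets $A_i\subset c^{-1}(i)$ whose union has full measure. Say that $y$ *sees* colour $i$ if $C(y)\cap A_i$ has positive length. This is a Borel condition on $y$, and it implies $c(y)\ne i$. We will find a closed walk of odd length whose vertices all see the same two colours.

Let $d$ be the spherical distance. Fix a nonprincipal ultrafilter on $\mathbb N$. Suppose we are given a point $x$, points $x_n\to x$, positive scales $\rho_n\to0$, and colours $i\ne j$.

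A *transversal* at $y\in C(x)$ over a compact interval $I$ of positive length is a sequence of $C^1$ curves $y_n:I\to S$, defined for large $n$, with
$$y_n\to y\text{ uniformly},\qquad|y_n'|=O(\rho_n),\qquad d(y_n(s),x_n)=\theta+\rho_ns .$$
Its *loss* is the ultralimit of the proportion of $s\in I$ for which $y_n(s)$ fails to see at least one of $i,j$. Let $\epsilon_x(y)$ be the infimum over $I$ of the supremum of the losses of all transversals at $y$ over $I$.

**Lemma 8.** *For infinitely many $x$, one can choose $x_n,\rho_n,i,j$ so that $\sum_{y\in C(x)}\epsilon_x(y)<\infty$.*

*Proof.* Take any $x$ such that $c$ is not almost everywhere constant on any neighbourhood of $x$. There are infinitely many such points, since the complement of a finite subset of $S$ is connected.

Work in normal coordinates at $x$. A *blow-up* is a weak-* limit $g=(g_1,\dots,g_4)$ on $\mathbb R^2$ of the functions $w\mapsto(1_{A_i}(x_n+\rho_nw))_i$, for some $x_n\to x$ and $\rho_n\to0$. The set of blow-ups is closed under translations, dilations and weak-* limits. Call a blow-up *monochromatic* if some $g_i$ equals 1 almost everywhere.

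Slide a small disc between density points of two different colours near $x$. At some position one of the colours has density exactly $1/2$. So some blow-up is not monochromatic. Among these, choose $g$ with the fewest nonzero coordinates.

For $y\in C(x)$, let $e_y$ be the unit tangent vector at $x$ pointing towards $y$. For any transversal at $y$,
$$\rho_n^{-1}\big(d(x_n+\rho_nw,\,y_n(s))-\theta\big)\longrightarrow s-\langle w,e_y\rangle$$
in $C^1$ on bounded sets of $(w,s)$. So the rescaled circles $C(y_n(s))$ are the images of the parallel lines $\langle w,e_y\rangle=s$ under maps that tend locally to the identity in $C^1$.

**Case 1: $g$ is the indicator vector of a partition of the plane.** Use sequences $x_n,\rho_n$ that produce $g$, and let $i,j$ be two colours that occur in $g$. We claim that, in every direction but at most one, some line contains density points of both colours.

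Suppose a direction fails. Then almost every line in this direction meets colour $i$ or colour $j$ in length zero. By the one-dimensional density theorem, for almost every such line, all limits of rescalings of $g$ at shrinking scales centred on that line omit $i$, or all omit $j$. By minimality these limits are monochromatic. Sliding a disc along the line shows that it cannot contain density points of two different colours. Thus $g$ is invariant under translations in this direction. Two such directions would make $g$ monochromatic. This proves the claim.

If a line $\langle w,e_y\rangle=s_0$ contains density points of both colours, take $I$ short and centred at $s_0$. Fubini's theorem on small squares around the two density points shows that all losses over $I$ are small. Hence $\epsilon_x(y)=0$ for all but at most two points $y$.

**Case 2: two coordinates $g_i,g_j$ are both positive on a set of positive measure.** Blowing up at a Lebesgue point, replace $g$ by a constant blow-up with $g_i,g_j>0$. Use sequences $x_n,\rho_n$ that produce it.

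Take finitely many points $y_a\in C(x)$ with pairwise non-parallel vectors $e_{y_a}$, and a transversal over $[-1,1]$ at each. On the rescaled disc $|w|\le2$, let $\psi_{a,n}$ be the indicator of the union of those circles of the $a$-th transversal whose centres do not see $i$. It vanishes almost everywhere on the rescaled $A_i$. Let $\psi_a$ be its weak ultralimit, and put $M=\sum_a\int\psi_a$.

For $a\ne a'$, the parameters of the two families of circles are local coordinates that converge in $C^1$ to independent linear coordinates. Hence $\psi_{a,n}\psi_{a',n}\to\psi_a\psi_{a'}$ weakly, and
$$\lim_n\Big\|\sum_a(\psi_{a,n}-\psi_a)\Big\|_2^2\le M.$$
The inner product of this sum with the rescaled $1_{A_i}$ tends to $-g_iM$. Cauchy–Schwarz gives $M\le4\pi/g_i^2$.

The number $\int\psi_a$ is at least the limiting proportion of parameters that fail to see $i$. The same argument applies to $j$. Each direction corresponds to two points of $C(x)$, so $\sum_y\epsilon_x(y)\le8\pi(g_i^{-2}+g_j^{-2})$. ∎

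Consider a closed walk in which each vertex is assigned a circle containing it. Call the walk *stable* if it persists, and varies smoothly, when the centres and radii of the assigned circles are perturbed independently for each vertex.

**Lemma 9.** *Let $x\ne x'$ be sufficiently close, and let $E\subset S$ be finite. There is a stable closed walk of odd length, with vertices assigned to $C(x)$ or $C(x')$, that avoids $E$ and visits no point more than four times.*

*Proof.* Put $\delta=d(x,x')$. Use polar coordinates $(\varrho,\varphi)$ about $x$, with $x'$ at angle 0. The circle $C(x')$ has equation $\varrho=\theta+\delta\cos\varphi+O(\delta^2)$. A point $(\varrho,\varphi)$ with $\varrho$ near $\theta$ has two neighbours on $C(x)$, at angles $\varphi\pm\alpha(\varrho)$, where
$$\cos\alpha(\varrho)=\cot\theta\,\tan(\varrho/2).$$
Put $\alpha_0=\alpha(\theta)$. Since $t>-1/2$, we have $0<\alpha_0<\pi$, so the intersections of circles used below are transverse. Since $t\ne0$, we have $\alpha'(\theta)\ne0$.

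Start at angle $\varphi$ on $C(x)$. Step forward to $C(x')$, forward again to $C(x)$, and then twice backward on $C(x)$. These four steps define a circle diffeomorphism
$$h(\varphi)=\varphi+2\alpha'(\theta)\,\delta\cos(\varphi+\alpha_0)+O(\delta^2),$$
with the error measured in $C^1$. For small $\delta$ it has exactly two fixed points. They are hyperbolic and nearly opposite; let $\varphi_+$ be the attracting one. Since $0<\alpha_0<\pi$, some closed arc $I_0$ centred at $\varphi_++\alpha_0$ contains neither fixed point.

On $I_0$, the iterates $h^N$ tend to the constant $\varphi_+$ in $C^1$. So for large $N$, the map $h^N+\alpha_0$ is a contraction of $I_0$ into its interior. Its fixed point $\varphi_N$ gives a closed walk of length $4N+1$. The walk is stable by the implicit function theorem.

The points $h^j\varphi_N$ are distinct. Every vertex is the image of one of them under one of four fixed injective maps. So no point is visited more than four times.

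The walk meets $E$ only if $\varphi_N$ lies in the backward $h$-orbit of a certain finite set independent of $N$. That orbit meets $I_0$ in finitely many points. The points $\varphi_N$ are distinct, since $I_0$ contains no periodic point of $h$. Hence the walk avoids $E$ for large $N$. ∎

*Proof of Theorem 3(a).* By Lemma 8 and compactness, there are arbitrarily close points $x\ne x'$ with the same pair of colours, say 1 and 2. Choose a finite set $E$ outside which $\epsilon_x$ and $\epsilon_{x'}$ have total sum less than $1/4$. Take the walk $y_1,\dots,y_p$ from Lemma 9. We can choose intervals $I_1,\dots,I_p$ so that the suprema of the losses at $y_a$ over $I_a$ sum to less than 1.

Choose $s_a\in I_a$ independently and uniformly. If $y_a$ is assigned to $C(x)$, replace its circle by the one with centre $x_n$ and radius $\theta+\rho_ns_a$. Otherwise use the centres and scales belonging to $x'$. For large $n$, stability gives a perturbed closed walk.

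Fix all parameters except $s_a$, at values that may depend on $n$. Then the $a$-th vertex traces a transversal at $y_a$ over $I_a$. So the ultralimit of the probability that this vertex fails to see one of the colours 1, 2 is at most the corresponding supremum of losses.

By the union bound, for some $n$ and some parameters, every vertex sees both 1 and 2. This closed walk of odd length is then properly coloured by 3 and 4, which is impossible. ∎

### 5.2 Large radii

*Proof of Theorem 3(b).* Let $c$ be a proper measurable $k$-colouring of $S$, with $\theta\le1$. Let $p(\varphi)$ be the probability that a uniformly random pair at spherical distance $\varphi$ is monochromatic. Expanding the colour indicators in spherical harmonics gives
$$p(\varphi)=\sum_na_nP_n(\cos\varphi),\qquad a_n\ge0,\quad\sum_na_n=1,\qquad p(\theta)=0.$$
Suppose $|\varphi/\theta-1|\le\varepsilon\le1/2$. By (1) and the bound $|\frac{d}{d\varphi}P_n(\cos\varphi)|\le n$,
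$$|P_n(\cos\varphi)-P_n(\cos\theta)|\le\min\big(n\theta\varepsilon,\ C(n\theta)^{-1/2}\big)\le C\varepsilon^{1/3},$$
with $C$ absolute. Hence $p(\varphi)\le C\varepsilon^{1/3}$.

By the de Bruijn–Erdős theorem, there is a finite unit-distance graph $\Gamma$ in the plane with $\chi(\Gamma)=\chi(\mathbb R^2)$. Map $\theta\Gamma$ into $S$ by the exponential map, and apply a uniformly random rotation. As $\theta\to0$, all its edges have length $(1+o(1))\theta$. So the expected number of monochromatic edges tends to 0, uniformly in $c$. For small $\theta$, some rotation therefore gives a proper $k$-colouring of $\Gamma$. Hence $k\ge\chi(\mathbb R^2)$. ∎
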